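\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\n{\mathbf n}
\def\bb{\mathbf b}
\def\p{\mathbf p}
\def\M{\mathsf M}
\def\LL{\mathsf L}
\def\T{\mathcal T}
\def\F{\mathcal F}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title[Curve operators and the colored Jones polynomial]
{Curve Operators, Colored Jones Polynomial and $SU(2)$ Representations of Knot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Curve operators on a Heegaard surface are used to study the colored Jones polynomial $J_N(q)$ of an arbitrary knot at $q=e^{2\pi i/k}$, $0<N<k$. Suppose that $k\to\infty$ and $q^N\to t$, where the Alexander polynomial $\Delta$ does not vanish at $t$ and no irreducible $SU(2)$ representation of the knot group has meridian eigenvalue $\sqrt t$. We prove that $J_N(q)\to1/\Delta(t)$, and that Rozansky's loop expansion, suitably truncated, gives $J_N(q)$ up to an exponentially small error. This extends the Melvin-Morton-Rozansky formula from small angles to the whole range predicted by Chern-Simons theory. The same argument proves, for every knot, the conjectures of Charles and March\'e on the microsupport and on the abelian part of the knot state.
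\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $J_N(q)$ be the Jones polynomial of a knot $K$ colored by the $N$-dimensional representation of $\mathfrak{sl}(2)$, and let $\Delta(t)$ be the symmetric Alexander polynomial, both equal to 1 for the unknot. The relation between them conjectured by Melvin and Morton \cite{MM} can be written as
\begin{equation}\label{mmr}
\lim_{N\to\infty}J_N(e^{z/N})=\frac1{\Delta(e^z)}.
\end{equation}
Rozansky \cite{R1} derived it from the Chern-Simons path integral, and Bar-Natan and Garoufalidis \cite{BG} proved it. Lin and Wang \cite{LW} computed the limit directly, by lifting the cycles of a random walk on a knot diagram to its cables, and Nagasaka \cite{N} has recently extended their method to all semisimple Lie algebras. In these works \eqref{mmr} is an identity of power series in $z$. This paper is about the range in which it holds numerically.

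The strongest earlier result for general knots is due to Garoufalidis and L\^e \cite{GL}. They proved that for $z$ in a small complex neighborhood of $0$, depending on $K$, there is an asymptotic expansion
\begin{equation}\label{loop}
J_N(e^{z/N})\sim\sum_{j\ge0}R_j(e^z)\Bigl(\frac zN\Bigr)^j .
\end{equation}
Here the $R_j$ are the rational functions of Rozansky's loop expansion \cite{R2}: $R_0=1/\Delta$, and $\Delta^{2j+1}R_j$ is a Laurent polynomial. When $q=e^{2\pi i/k}$ with $k$ an integer, Chern-Simons theory predicts that the expansion persists, as $N/k$ grows, until one meets a zero of $\Delta$ or an irreducible $SU(2)$ representation. Charles and March\'e \cite{CM1} deduced the leading term on this range from two conjectures about the knot state, a theta function whose coefficients are the colored Jones polynomials. These conjectures were proved for the figure eight knot and the torus knots \cite{CM1,C}, by means of explicit $q$-difference equations.

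We prove both conjectures for all knots, with exponentially small errors (Theorem~\ref{cm}). For the colored Jones polynomial itself the result is as follows (Theorem~\ref{main}). Let $\Omega_K$ be the set of $t$ on the unit circle such that $\Delta(t)\ne0$ and no irreducible $SU(2)$ representation of the knot group has meridian eigenvalue $\sqrt t$. For each compact subset of $\Omega_K$ there are $\delta,c>0$ such that
$$J_N(e^{2\pi i/k})=\sum_{j<\delta k}R_j(e^{2\pi iN/k})\Bigl(\frac{2\pi i}k\Bigr)^j+O(e^{-ck})$$
whenever $0<N<k$ and $e^{2\pi iN/k}$ lies in that subset. Every component of $\Omega_K$ is covered, and there is no hypothesis on the knot or on its character variety.

To prove this, we obtain $K$ from the unknot by surgery and damp the large colors in the surgery formula, with a complex strength $s$. When $s$ is large, perturbation theory evaluates the damped sum up to an exponentially small error. Unitarity and the maximum principle carry this estimate to small $s$ with $\re s>0$. On the other side of the imaginary axis, the growth of the damped sum is controlled by $SU(2)$ representations, because the curve operators of a Heegaard surface are Hermitian and almost commute. If only abelian representations are present, the gain on the right half of a small circle around $s=0$ exceeds the loss on the left half, and subharmonicity gives the estimate at $s=0$.

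Several ingredients come from elsewhere. The idea that the perturbative part of a surgery formula comes from small colors is Rozansky's \cite{R1}. The formal Gaussian calculus of Section 3.1 is a variant of those in \cite{R2,GK,BV}. Curve operators are treated as semiclassical observables in \cite{CM1,MP}. The last step is modeled on the subharmonicity arguments of analytic microlocal analysis \cite{S}.

We do not compute the contribution of the irreducible representations, which is the subject of a further conjecture in \cite{CM2}. The sharpness of our hypotheses is discussed in Section 4.2.

\section{Curve operators and $SU(2)$ representations}

\subsection{Representations of the knot group}

Fix a knot $K$, with exterior $E_K$, meridian $\mu$ and longitude $\lambda$. Unless another group is named, representations take values in $SU(2)$. A representation $\rho$ of $\pi_1(E_K)$ {\it lies over} $m\in S^1$ if $m$ is an eigenvalue of $\rho(\mu)$. It lies over $(m,l)\in S^1\times S^1$ if $\rho(\mu)$ and $\rho(\lambda)$ have a common eigenvector with eigenvalues $m$ and $l$. Thus $m^2\in\Omega_K$ means that $\Delta(m^2)\ne0$ and that every representation over $m$ is abelian. The sign of $m$ is irrelevant, since $\rho$ may be multiplied by the character $\mu\mapsto-1$.

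The following fact is well known. We include a short proof.

\begin{lm}\label{open}
If an abelian representation over $m$ is a limit of irreducible ones, then $\Delta(m^2)=0$. Hence $\Omega_K$ is open. It contains $1$.
\end{lm}

\begin{proof}
An irreducible representation sends the Wirtinger generators $x_i$ to quaternions $\cos\theta+u_i\sin\theta$, where $0<\theta<\pi$ and the $u_i\in S^2$ are not all equal. A relation $x_j=x_i^{\epsilon}x_{j'}x_i^{-\epsilon}$ says that rotation about $u_i$ through $2\epsilon\theta$ takes $u_{j'}$ to $u_j$. Along our sequence the diameter of $\{u_i\}$ tends to $0$. If $\sin\theta\to0$, this is because the rotations tend to the identity, and otherwise it is because the limit is abelian.

Keep $u_1$ fixed, rescale the diameter to 1, and pass to a subsequence. We obtain complex numbers $z_i$, not all zero, with $z_1=0$ and
$$z_j=t^{\epsilon}z_{j'}+(1-t^{\epsilon})z_i,\qquad t=m^{\pm2}.$$
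These are the equations of the random walk in \cite[Section 2]{LW}. With the first row and column removed, their determinant is $\Delta(t)$ up to a unit, so $\Delta(t)=0$. Openness follows from the compactness of the space of representations. Finally, $\Delta(1)=1$, and a representation with central meridian is abelian.
\end{proof}

\subsection{A damped surgery formula}

The level $k\ge3$ runs through the integers, or through any infinite set of them. Put
$$h=\frac{2\pi i}k,\qquad q^x=e^{hx},\qquad A=-q^{1/4},\qquad [n]=\frac{\sinh(nh/2)}{\sinh(h/2)}.$$
The letters $C,c$ denote positive constants independent of $k$, which may change from line to line. {\it Exponentially small} means $O(e^{-ck})$. Inner products are linear in the first variable.

We use the $SU(2)$ topological quantum field theory $\mathcal V_k$ of \cite{BHMV} at this value of $A$, with the conventions of \cite[Section 2]{CM1}. Besides the surgery formula, we need the following standard facts.

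\begin{enumerate}
\item The theory is unitary. The Kauffman bracket skein algebra $\mathcal S(\Sigma)$ of a closed surface, taken over $\mathbb C[A^{\pm1}]$, acts on the Hilbert space $\mathcal V_k(\Sigma)$. A simple closed curve acts by a Hermitian operator whose eigenvalues are among $-2\cos(\pi n/k)$, $0<n<k$.
\item The invariant of $S^3$ is $\sqrt{2/k}\,\sin(\pi/k)$, and connected sum with $S^1\times S^2$ divides an invariant by this number. By doubling, the map attached to a fixed handlebody or compression body has norm at most $k^C$.
\item The space $\mathcal V_k(\partial E_K)$ is the space of odd functions in $\ell^2(\mathbb Z/2k)$, the variable being the color of $K$. Put
$$(\M u)(N)=q^{N/2}u(N),\qquad(\LL u)(N)=u(N+1).$$
With $\mu$ suitably oriented, the curves $\mu,\lambda,\mu\lambda$ act by $-(\mathsf U+\mathsf U^{-1})$, where $\mathsf U=\M,\ \LL,\ q^{1/4}\M\LL$ respectively.
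\end{enumerate}

Up to normalization, the vector attached to $E_K$ is the odd function $Z_k$ with
$$Z_k(N)=\sin(\pi N/k)\,J_N(q),\qquad 0<N<k.$$

By changing crossings, we obtain $K$ from an unknot $U$ through surgery on an unlink $\Gamma=\Gamma_1\cup\dots\cup\Gamma_r$ with framings $\epsilon_a=\pm1$ and $\operatorname{lk}(\Gamma_a,U)=0$. Draw $\Gamma$ in an annulus around $U$, with each component of writhe zero, and cut along a radius to get a tangle. Color $\Gamma_a$ by the $n_a$-dimensional module $V_{n_a}$, and let $\mathsf T$ be the Reshetikhin-Turaev operator of the tangle. With $H$ the Cartan generator and $\n=(n_1,\dots,n_r)$, put
$$\F(t,\n)=\Tr\,(t^{H/2}\,\mathsf T).$$
The Hopf link colored by $V_N$ and $V_n$ has invariant $[Nn]=[N]\Tr_{V_n}q^{NH/2}$. Decomposing the domain of $\mathsf T$ into irreducibles for generic $q$, we see that $\F(t,\n)=\F(t^{-1},\n)$ and that the zero framed link $U\cup\Gamma$ has invariant $[N]\F(q^N,\n)$. The surgery formula therefore reads
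\begin{equation}\label{surg}
J_N(q)=\sum_{0<n_a<k}\F(q^N,\n)\prod_{a=1}^r\frac{[n_a]\,q^{\epsilon_an_a^2/4}}{G_{\epsilon_a}},
\qquad G_\epsilon=\sum_{n=1}^{k-1}[n]^2q^{\epsilon n^2/4}.
\end{equation}
For $s\in\mathbb C$, let $W_k(s,q^N)$ be the same sum with the extra weight $e^{-skY(\n)}$, where
$$Y(\n)=\frac1\pi\sum_a\Bigl(1-\cos\frac{\pi n_a}k\Bigr).$$
Let $Z_k^s\in\ell^2(\mathbb Z/2k)$ be the function $N\mapsto\sin(\pi N/k)\,W_k(s,q^N)$. Then $Z^0_k=Z_k$.

Let $\gamma_a\subset E_K$ be a zero framed meridian of $\Gamma_a$. It is null-homologous in $E_K$, since all linking numbers vanish and $\epsilon_a=\pm1$. Choose a Heegaard surface $\Sigma$ that splits $E_K$ into a handlebody and a compression body, and on which the $\gamma_a$ lie as disjoint simple curves with the surface framing. Such a surface is obtained by projecting the framed link $\bigcup\gamma_a$ to any Heegaard surface and stabilizing at each crossing.

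Let $\{\alpha_i\}$ and $\{\beta_j\}$ bound complete systems of disks in the handlebody and in the compression body. In $\mathcal S(\Sigma)$ put
$$D=\sum_i(\alpha_i+A^2+A^{-2}),\quad D'=\sum_j(\beta_j+A^2+A^{-2}),\quad Y=\frac1{2\pi}\sum_a(\gamma_a+2).$$
The compression body is a collar of $\partial E_K$ with 1-handles attached. So each simple curve $\gamma$ on $\partial E_K$ can be pushed across it to a simple curve $\tilde\gamma$ on $\Sigma$.

\begin{lm}\label{heeg}
There are $v\in\mathcal V_k(\Sigma)$ and $\Phi:\mathcal V_k(\Sigma)\to\ell^2(\mathbb Z/2k)$, of norm at most $k^C$, such that
$$Dv=0,\qquad\Phi D'=0,\qquad\gamma\,\Phi=\Phi\,\tilde\gamma,\qquad Z_k^s=\Phi\,e^{-skY}v.$$
If any weight $g(\n)$ is inserted in \eqref{surg}, where $0<N<k$, the sum has absolute value at most $k^C\max|g|$.
\end{lm}

\begin{proof}
Let $v$ and $\Phi$ be the invariants of the handlebody and of the compression body. Rescale $\Phi$, by a factor of polynomial size, so that $\Phi v=Z_k$. The first three identities follow by isotopy, since a trivial circle has value $-A^2-A^{-2}$.

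Inserting $\gamma_a$ multiplies the term $\n$ of \eqref{surg} by $-2\cos(\pi n_a/k)$. Any weight $g$ is a polynomial in these $r$ numbers. The same polynomial in the commuting Hermitian operators $\gamma_a$ has norm at most $\max|g|$. Inserting it between $\Phi$ and $v$ gives the weighted sum multiplied by $\sin(\pi N/k)\ge2/k$. This proves the remaining claims.
\end{proof}

\subsection{Two estimates for curve operators}

Let $\mathcal A$ be one of the following two algebras over $\mathbb C[A^{\pm1}]$. Each has a compact {\it phase space}, and a homomorphism to the continuous functions on it, called the {\it symbol}, which sends $A$ to $-1$.

\begin{enumerate}
\item The skein algebra $\mathcal S(\Sigma)$, acting on $\mathcal V_k(\Sigma)$. The phase space is $\operatorname{Hom}(\pi_1\Sigma,SU(2))$, and a curve $\gamma$ has symbol $-\tr\rho(\gamma)$.
\item The quantum torus, generated by $\M^{\pm1},\LL^{\pm1}$ with $\LL\M=A^2\M\LL$ and acting on $\ell^2(\mathbb Z/2k)$. The phase space is $S^1\times S^1$, and $\M,\LL$ have symbols $m,l$.
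\end{enumerate}

Both algebras are finitely generated (see \cite{B2} for the first) and commutative modulo $A+1$. Each element acts with norm bounded independently of $k$. We call an element Hermitian if it acts by Hermitian operators for all $k$.

\begin{lm}\label{garding}
Let $a\in\mathcal A$ be Hermitian, with symbol everywhere less than $b$. Then $a\le b$ as an operator for all large $k$.
\end{lm}

\begin{proof}
Consider the $C^*$-algebra of bounded sequences of operators modulo those tending to $0$. The closure of the image of $\mathcal A$ is a commutative $C^*$-subalgebra. The upper limit of the largest eigenvalue of $a$ lies in the spectrum of the image of $a$, so it equals $\chi(a)$ for a character $\chi$ of this subalgebra. It suffices to show that $\chi$ evaluates symbols at a point of the phase space. For the quantum torus this is clear.

For the skein algebra, Bullock's theorem \cite{B1} gives $\rho:\pi_1\Sigma\to SL_2(\mathbb C)$ with $\chi(\gamma)=-\tr\rho(\gamma)$ for all loops $\gamma$. Simple loops have trace in $[-2,2]$, and so all traces are real by the skein relation. A real character is the character of a representation in $SU(2)$ or in $SL_2(\mathbb R)$ \cite[Proposition III.1.1]{MS}. It remains to treat $SL_2(\mathbb R)$; compare \cite{BGMW}.

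View $\Sigma$ as a $4g$-gon with opposite sides identified. The $2g$ loops through the center joining midpoints of opposite sides generate $\pi_1\Sigma$. Any two of them cross exactly once, so their commutator is freely homotopic to a simple loop and has trace at most 2. For $x,y\in SL_2(\mathbb R)$ we have
$$\tr[x,y]=\begin{cases}
2+\bigl(\sum y_{ij}^2-2\bigr)\sin^2\theta&\text{if $x$ is the rotation through $\theta$},\\
2+u^2y_{21}^2&\text{if $x=\pm\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$}.
\end{cases}$$
If some generator is elliptic, the first formula shows that $\rho$ is conjugate into $SO(2)$. Otherwise all generators have trace $\pm2$, and the second formula makes them simultaneously triangular. Then $\rho$ has the character of a representation in $\{\pm1\}$. In both cases the character comes from $SU(2)$.
\end{proof}

\begin{lm}\label{agmon}
Let $a_1,\dots,a_d\in\mathcal A$ be Hermitian. There are $C,\tau_0>0$ with the following property. If $|z_i|\le1$ and $\sum(\re z_i)a_i\le b$ as an operator at level $k$, then
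$$\bigl\|e^{\tau kz_1a_1}\cdots e^{\tau kz_da_d}\bigr\|\le e^{k(b\tau+C\tau^2)}\qquad\text{for $0\le\tau\le\tau_0$}.$$
\end{lm}

\begin{proof}
Choose finitely many generators of $\mathcal A$ over $\mathbb C$, including $A^{\pm1}$ and the $a_i$. The commutator of two generators is $A+1$ times a fixed polynomial in the generators, and $k|A+1|\le\pi/2$. So $k\operatorname{ad}a_i$ sends a word of length $\ell$ to a combination of words of length at most $\ell+C$, whose coefficients have total absolute value at most $C\ell$. A word of length $\ell$ has norm at most $C^\ell$. Hence applying $j$ of these derivations to a generator gives an operator of norm at most $C^{j+1}j!$.

Let $P_i(\tau)$ be the product of the first $i$ exponentials. Expanding each conjugation as an exponential series, we get
$$\|P_{i-1}a_iP_{i-1}^{-1}-a_i\|\le\sum_{j\ge1}C^{j+1}(d\tau)^j=O(\tau)$$
for small $\tau$, uniformly in $k$. Therefore $P_d'=k\bigl(\sum z_ia_i+O(\tau)\bigr)P_d$. For every vector $u$ this gives
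$$\frac d{d\tau}\|P_du\|^2\le2k(b+C\tau)\|P_du\|^2,$$
and the lemma follows by integration.
\end{proof}

\subsection{Localization at representations}

A bounded sequence $\xi_k\in\ell^2(\mathbb Z/2k)$ is {\it concentrated at $m$} if, for every neighborhood of $m$, its projection to the eigenspaces of $\M$ with eigenvalue outside that neighborhood is exponentially small. It is {\it concentrated at $(m,l)$} if the same also holds for $\LL$ and $l$.

Let $\omega$ stand for either $m$ or $(m,l)$. In these two cases, define an element of the quantum torus by
$$\begin{aligned}
B&=(\mu+2\re m)^2,\\
B&=(\mu+2\re m)^2+(\lambda+2\re l)^2+(\mu\lambda+2\re ml)^2,
\end{aligned}$$
respectively, where $\mu\lambda$ denotes the single curve in that class. Let $\tilde B\in\mathcal S(\Sigma)$ be the same expression in the curves pushed to $\Sigma$, so that $B\Phi=\Phi\tilde B$.

The symbols of $\tilde B$, $D$ and $D'$ are nonnegative. The only element of $SU(2)$ with trace 2 is the identity. So the common zeros of these three symbols are exactly the representations of $\pi_1(E_K)$ lying over $\omega$.

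\begin{lm}\label{test}
Let $\xi_k$ be concentrated at $\omega$, and let $\varepsilon>0$. For every sufficiently small $\tau>0$ we have $\|e^{\tau kB}\xi_k\|=O(e^{\varepsilon\tau k})$.
\end{lm}

\begin{proof}
Let $f$ be a continuous real function on $S^1$ with $f(m)=0$. Splitting $\xi_k$ according to whether $f<\varepsilon$, we get
$$\|e^{\tau kf(\M)}\xi_k\|\le Ce^{\varepsilon\tau k}+Ce^{(\tau\max f-c)k}=O(e^{\varepsilon\tau k})$$
for small $\tau$. This proves the case $\omega=m$.

For $\omega=(m,l)$, put $b_1=\kappa|\M-m|^2$ and $b_2=\kappa|\LL-l|^2$. The symbol of $B$ vanishes at $\omega$. So for large $\kappa$ the symbol of $2B-b_1-b_2$ is less than $\varepsilon$. Now
$$\|e^{\tau kB}\xi_k\|^2=\bigl\langle(e^{-\tau kb_1}e^{2\tau kB}e^{-\tau kb_2})\,e^{\tau kb_2}\xi_k,\ e^{\tau kb_1}\xi_k\bigr\rangle.$$
By Lemmas~\ref{garding} and \ref{agmon}, and the first estimate applied to $\M$ and to $\LL$, this is $O(e^{4\varepsilon\tau k})$ for small $\tau$. As $\varepsilon$ is arbitrary, the lemma follows.
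\end{proof}

\begin{pro}\label{loc}
Let $\xi_k$ be concentrated at $\omega$.

1. If no representation of the knot group lies over $\omega$, then $\langle Z_k,\xi_k\rangle$ is exponentially small.

2. Suppose that every representation over $\omega$ is abelian, and let $\varepsilon>0$. For every sufficiently small $\tau>0$,
$$\max_{|s|=\tau}|\langle Z_k^s,\xi_k\rangle|=O(e^{\varepsilon\tau k}).$$
\end{pro}

\begin{proof}
By Lemma~\ref{heeg}, for all $\kappa,\tau>0$,
\begin{equation}\label{insert}
\langle Z_k^s,\xi_k\rangle=\bigl\langle\Phi\,\bigl(e^{-\kappa\tau k\tilde B}e^{-\kappa\tau kD'}e^{-skY}e^{-\kappa\tau kD}\bigr)v,\ e^{\kappa\tau kB}\xi_k\bigr\rangle.
\end{equation}

1. The symbol of $\tilde B+D'+D$ is greater than $3\varepsilon$ for some $\varepsilon>0$. Take $s=0$, $\kappa=1$ and $\tau$ small. By Lemmas~\ref{garding} and \ref{agmon}, the product in parentheses has norm at most $e^{-2\varepsilon\tau k}$ for large $k$. Lemma~\ref{test} then bounds \eqref{insert} by $k^Ce^{-\varepsilon\tau k}$.

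2. An abelian representation is trivial on each $\gamma_a$. So the symbol of $Y$ vanishes wherever that of $\tilde B+D'+D$ does. By compactness and Lemma~\ref{garding}, there is $\kappa$ such that
$$Y-\kappa(\tilde B+D'+D)\le\varepsilon/4$$
for large $k$. Since $Y\ge0$, the inequality still holds with $Y$ replaced by $-\re(s/\tau)Y$, where $|s|=\tau$. By Lemma~\ref{agmon}, the product in parentheses has norm at most $e^{\varepsilon\tau k/2}$ when $\tau$ is small. By Lemma~\ref{test}, the last vector in \eqref{insert} has norm $O(e^{\varepsilon\tau k/4})$ when $\tau$ is small. The norms of $\Phi$ and $v$ are polynomial in $k$, and the claim follows.
\end{proof}

\section{The colored Jones polynomial at roots of unity}

\subsection{State sum for the surgery link}

In this subsection $h$ is a free variable and $q=e^h$. Put
$$\phi(n)=\frac2h\Bigl(\cosh\frac{hn}2-1\Bigr)-\frac{hn^2}4,\qquad
\Theta(\n)=\F(t,\n)\prod_ae^{\epsilon_ah/2}\,\frac{\sinh(hn_a/2)}{h/2}\,e^{is\phi(n_a)}.$$
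As we will see in \eqref{gsum}, $W_k$ is a sum of $\Theta$ against a Gaussian weight. We need both the algebraic form and the size of the Taylor coefficients of $\Theta$.

Let $\mathcal U$ be the classical enveloping algebra of $\mathfrak{sl}(2)$ over $\mathbb C[s,t^{\pm1}]$, with generators $H,X^+,X^-$. Symmetrization identifies a tensor power of $\mathcal U$ with the polynomials in commuting variables $y=(H_a,X_a^+,X_a^-)$, one triple for each factor. A power series in $h$ with coefficients in such a tensor power is {\it Gaussian with exponent $Q$} if the substitution $y\mapsto y/\sqrt h$ turns it into
\begin{equation}\label{gauss}
e^{Q(y)}\Bigl(1+\sum_{j\ge1}h^{j/2}u_j(y)\Bigr),\qquad\deg u_j\le3j,
\end{equation}
where $Q$ is a quadratic form and the $u_j$ are polynomials. In particular, the coefficient of $h^d$ in a Gaussian series has degree at most $2d$.

\begin{lm}\label{calc}
1. Gaussian series are preserved by tensor products, by the automorphisms $X^\pm\mapsto t^{\pm w}X^\pm$ of one factor $(w\in\mathbb Z)$, and by multiplying two factors together. The exponents are respectively added, transformed by the automorphism, and restricted to the diagonal.

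2. If $u=\sum_{d\ge1}h^du^{(d)}$ and $\deg u^{(d)}\le d+1$, then $e^u$ is Gaussian. Its exponent is the quadratic part of $u^{(1)}$.
\end{lm}

\begin{proof}
1. Only multiplication needs an argument. Let $\mathrm{CH}_i$ be the part of degree $i$ of the Campbell-Hausdorff series. In the rescaled variables, multiplying the factors with variables $y'$ and $y''$ amounts to applying
\begin{equation}\label{ch}
\exp\Bigl(\sum_{i\ge1}h^{i/2}\langle y,\mathrm{CH}_{i+1}(\partial',\partial'')\rangle\Bigr)
\end{equation}
and setting $y'=y''=y$. This is checked on exponentials of linear functions. Since $i+2\le3i$, the coefficient of $h^{j/2}$ in \eqref{ch} has total degree at most $3j$ in $y,\partial',\partial''$. Each of these variables and derivatives raises the degree of the polynomial multiplying $e^Q$ by at most one. So the form \eqref{gauss} is preserved.

2. After rescaling, $u=Q+\sum_{j\ge1}h^{j/2}P_j$ with $\deg P_j\le j+2\le3j$. Write $e^{\tau u}=e^{\tau Q}\sum_{j\ge0}h^{j/2}u_j(\tau)$, and expand $\partial_\tau e^{\tau u}=u\,e^{\tau u}$ by \eqref{ch}. The ordinary product with $Q$ cancels. Thus $u_0=1$, and $\partial_\tau u_j$ is expressed through $u_0,\dots,u_{j-1}$. By induction, the terms containing some $P_i$ have degree at most $3j$. In each remaining term at least one derivative falls on the left factor $Q$. It lowers the degree by one instead of raising it by one, which offsets $\deg Q=2$. So these terms also have degree at most $3j$.
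\end{proof}

Each $\Gamma_a$ lifts to closed curves in the universal cover of $S^3\setminus U$. Choose one lift of each, and let $\Lambda(t)$ be the equivariant linking matrix: the coefficient of $t^w$ in $\Lambda_{ab}$ is the linking number of the lift of $\Gamma_a$ with the $w$-th translate of the lift of $\Gamma_b$. Self-linking is measured with the lifted zero framing. Then $\Lambda(1)=0$, and $\Lambda(t)$ is Hermitian for $|t|=1$. Write $\boldsymbol\epsilon=\operatorname{diag}(\epsilon_a)$. The matrix $\boldsymbol\epsilon+\Lambda(t)$ presents the Alexander module of $K$ \cite[Section 7C]{Rol}, so up to a unit
\begin{equation}\label{alex}
\det(\boldsymbol\epsilon+\Lambda(t))=\Delta(t).
\end{equation}

\begin{lm}\label{univ}
There is a Gaussian series $\mathcal Z\in\mathcal U^{\otimes r}[[h]]$, with exponent $Q=\sum\Lambda_{ab}(t)X_a^+X_b^-$, such that
$$\Theta(\n)=n_1\cdots n_r\,\Tr_{V_{n_1}\otimes\dots\otimes V_{n_r}}\mathcal Z.$$
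\end{lm}

\begin{proof}
The Casimir element $\mathsf C=(H-1)^2+4X^+X^-$ acts on $V_n$ by $n^2$. The generators of the quantum group can be realized on every classical module $V_n$ as $\mathsf F=X^-$ and $\mathsf E=\varphi X^+$, where
$$\varphi=\frac{2\cosh(h\sqrt{\mathsf C}/2)-2\cosh(h(H-1)/2)}{(\mathsf C-(H-1)^2)\,\sinh^2(h/2)}.$$
Indeed, this gives $\mathsf{EF}=[\frac{n+H-1}2][\frac{n-H+1}2]$. The series $\varphi$ has constant term 1, and its coefficient of $h^d$ has degree at most $d$. The $R$-matrix \cite[Chapter 4]{O} is
\begin{equation}\label{rmat}
\mathcal R=q^{H\otimes H/4}\sum_{j\ge0}\frac{q^{j(j-1)/4}}{[j]!}\,x^j
=q^{H\otimes H/4}\exp\sum_{j\ge1}\frac{(1-q^{-1})^j}{j(1-q^{-j})}\,x^j,
\end{equation}
with $x=(q^{1/2}-q^{-1/2})\,\mathsf E\otimes\mathsf F$. The $j$-th term of the last sum is $h^{2j-1}(\mathsf E\otimes\mathsf F)^j$ times a scalar power series. By Lemma~\ref{calc}, $\mathcal R^{\pm1}$ is Gaussian with exponent $\pm(H\otimes H/4+X^+\otimes X^-)$.

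Rotate the crossings so that both strands point upward. To compute $\F$, place $\mathcal R^{\pm1}$ at each crossing, with its first factor on the overpass. Place $1$ or $q^{\pm H/2}$ at each maximum and minimum, and $t^{\pm H/2}$ at each passage through the cut. Then multiply along each component and take traces.

Since $\operatorname{lk}(\Gamma_a,U)=0$, the factors $t^{\pm H/2}$ on $\Gamma_a$ cancel when they are moved together. Moving them conjugates each other factor by $t^{wH/2}$, where $w$ numbers the sheet containing that factor on the chosen lift. By Lemma~\ref{calc} the product is Gaussian. A crossing of $\Gamma_a$ on sheet $w$ over $\Gamma_b$ on sheet $w'$ contributes $\pm(H_aH_b/4+t^{w-w'}X_a^+X_b^-)$ to the exponent, according to its sign. With the sheets numbered in the appropriate direction, these terms add up to $Q$, because $\Lambda(1)=0$.

Finally, the logarithm of $e^{\epsilon h/2}e^{is\phi(n)}\sinh(hn/2)/(hn/2)$ is a series in $h$ and $n^2=\mathsf C$. It satisfies the hypothesis of Lemma~\ref{calc}(2) and has no term $h\mathsf C$. So the remaining factors of $\Theta/(n_1\cdots n_r)$ are Gaussian with exponent $0$.
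\end{proof}

We will use the character formula
\begin{equation}\label{char}
\Tr_{V_n}e^{x_0H+x_+X^++x_-X^-}=\frac{\sinh n\zeta}{\sinh\zeta},\qquad\zeta^2=x_0^2+x_+x_-.
\end{equation}
It shows that the trace of an element of degree $i$ is $n$ times a polynomial in $n^2$ of degree at most $i/2$. So Lemma~\ref{univ} gives an expansion
\begin{equation}\label{taylor}
\Theta(\n)=\prod_an_a^2\ \sum_{j\ge0}h^j\sum_{\bb\in\mathbb Z_{\ge0}^r}c_{j,\bb}\prod_a(hn_a^2)^{b_a},\qquad c_{j,\bb}\in\mathbb C[s,t^{\pm1}].
\end{equation}
Write $b=b_1+\dots+b_r$.

\begin{lm}\label{size}
There is $C_0$ such that the following hold whenever $\sigma\ge1$, $|s|\le\sigma^2$ and $|t|=1$.

1. $|\Theta(\n)|\le e^{C_0\nu}$ for integers $1\le n_a\le\nu$ and $|h|\le1/(\sigma\nu)$.

2. $|c_{j,\bb}|\le C_0(C_0\sigma)^{j+b}\,j!/b!$.
\end{lm}

\begin{proof}
All constants in this proof are independent of $\sigma$.

1. We estimate the state sum as in \cite{GL}. In the standard weight bases, a nonzero entry of $\mathcal R^{\pm1}$ is, up to sign, the product of a power of $q^{1/4}$, a quantum binomial coefficient with entries at most $\nu$, and at most $\nu$ factors $q^{i/2}-q^{-i/2}$. Its exponents are $O(\nu^2)$, and its coefficients have total absolute value at most $4^\nu$. There are at most $\nu^C$ states. Hence $|\F|\le e^{C\nu}$ for $|h|\le1/\nu$. Moreover $|s\phi(n_a)|\le\sigma^2|h|^3\nu^4\le\nu$, and the other factors of $\Theta$ are $O(\nu)$.

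2. Put $d=j+b$ and $\nu=2d+3$. The coefficient of $h^d$ in $\Theta$ is a polynomial of degree less than $\nu$ in each $n_a$. By part 1 and Cauchy's inequality, it is bounded by $e^{C\nu}(\sigma\nu)^d$ on $\{1,\dots,\nu\}^r$. Lagrange interpolation extends this bound to the polydisk $|n_a|\le\nu$, at the cost of a factor $(4\nu)^{\nu-1}/(\nu-1)!\le e^{4\nu}$ for each variable. Cauchy's inequality in $\n$ now gives
$$|c_{j,\bb}|\le e^{C\nu}\sigma^d\nu^{d-2b}=e^{C\nu}\sigma^{j+b}\nu^{j-b}.$$
Since $\nu^j\le e^\nu j!$ and $\nu^b\ge b!$, the claim follows.
\end{proof}

Formal Gaussian integration of \eqref{taylor} produces the following power series in $\p=(p_1,\dots,p_r)$:
$$w_j(\p,s,t)=\sum_\bb c_{j,\bb}\prod_a(2b_a+1)!!\,(-2p_a)^{b_a}.$$
We have $\prod(2b_a+1)!!\le3^bb!$. So, under the hypotheses of Lemma~\ref{size}, these series converge and satisfy
\begin{equation}\label{smallp}
|w_j|\le2^rC_0(C_0\sigma)^jj!\qquad\text{for }|p_a|\le1/(12C_0\sigma).
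\end{equation}

\begin{lm}\label{rat}
Let $P=\operatorname{diag}(p_a)$ and $\mathcal D=\det(I+P\Lambda(t))$. Then $\mathcal D^{3j+1}w_j$ is a polynomial in $\p,s,t^{\pm1}$, of degree at most $3j(r+1)$ in $\p$.
\end{lm}

\begin{proof}
The linear substitution $n^{2b+2}\mapsto(2b+1)!!\,(-2p/h)^b$, made in each variable, takes $\Theta$ to $\sum h^jw_j$. It takes $n$ times \eqref{char} to $e^{-p\zeta^2/h}\,\zeta/\sinh\zeta$. Each coefficient in $h$ and $\p$ receives only finitely many contributions, so we may apply it to $\mathcal Z$ term by term.

In the rescaled variables, this has two steps. First apply the differential operator $\prod_a\sqrt h\zeta_a/\sinh(\sqrt h\zeta_a)$, with $x=\partial_y$. It preserves the form \eqref{gauss}. Then apply the linear functional $\mathbb E$ defined by $\mathbb E\,e^{\langle x,y\rangle}=\exp(-\sum p_a\zeta_a^2)$. It follows that $w_j=\mathbb E(e^Qu)$ for a polynomial $u$ over $\mathbb C[s,t^{\pm1}]$ of degree at most $6j$.

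Completing the square gives
$$\mathbb E\,e^{Q+\langle x,y\rangle}=\mathcal D^{-1}\exp\Bigl(-\sum_ap_ax_{a,0}^2-x_-^{\mathsf t}(I+P\Lambda)^{-1}P\,x_+\Bigr).$$
The coefficients of the quadratic form on the right, multiplied by $\mathcal D$, are polynomials of degree at most $r+1$ in $\p$. Applying $u(\partial_x)$ at $x=0$ produces products of at most $3j$ of these coefficients.
\end{proof}

\subsection{Expansion of the damped sum}

We return to $h=2\pi i/k$. From now on $w_j$ denotes the rational function given by Lemma~\ref{rat}, and $p_a=1/(\epsilon_a+is)$. For $\delta>0$ put
$$\widehat W_k(s,t)=\prod_a(1+i\epsilon_as)^{-3/2}\sum_{j<\delta k}h^jw_j(\p,s,t).$$

\begin{pro}\label{half}
Let $\T\subset S^1$ be a compact set containing no zero of $\Delta$. There are $\eta,\delta_0>0$ such that the following hold for each $\delta\in(0,\delta_0]$.

1. For $|s|\le\eta$ and $t\in\T$ we have $|w_j|\le C^{j+1}j!$. The function $\widehat W_k$ is holomorphic in $s$ and uniformly bounded there.

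2. For $|s|\le\eta/2$, $\re s\ge0$ and $t=q^N\in\T\setminus\{1\}$,
$$|W_k(s,t)-\widehat W_k(s,t)|\le k^Ce^{-ck\re s}.$$
\end{pro}

\begin{proof}
By \eqref{alex}, we can choose $\eta\le1/2$ so that for $t\in\T$ the eigenvalues of the Hermitian matrix $\boldsymbol\epsilon+\Lambda(t)$ have absolute value at least $2\eta$. Fix $\sigma$ large in terms of $C_0$, put $s_1=\sigma^2/2$, and consider the rectangle
$$-\eta\le\re s\le s_1,\qquad|\im s|\le\eta.$$
On this rectangle $|s|\le\sigma^2$ and $|p_a|\le2$, and $\mathcal D=\det P\cdot\det(\boldsymbol\epsilon+\Lambda+is)$ is bounded away from $0$.

1. Regard $\p$ for a moment as independent of $s$. By \eqref{smallp}, the polynomial $\mathcal D^{3j+1}w_j$ is bounded by $C^{j+1}j!$ on a fixed small polydisk. Its degree is $O(j)$, so Cauchy's inequality gives a bound of the same form for $|p_a|\le2$. Hence $|w_j|\le C^{j+1}j!$ on the whole rectangle. For small $\delta$, the terms of $\widehat W_k$ are then dominated there by a convergent geometric series.

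2. We first show that $W_k-\widehat W_k$ is exponentially small on the side $\re s=s_1$. Put
$$I_\epsilon(s)=\int_{\mathbb R}n^2e^{h(\epsilon+is)n^2/4}dn=I_\epsilon\,(1+i\epsilon s)^{-3/2},\qquad I_\epsilon=-\frac{2\epsilon}h\sqrt{2k}\,e^{i\pi\epsilon/4}.$$
The Gauss sum $\sum_{n\bmod2k}q^{\epsilon n^2/4}$ equals $\sqrt{2k}\,e^{i\pi\epsilon/4}$. Completing the square, we find
$$G_\epsilon=\sqrt{2k}\,e^{i\pi\epsilon/4}\,\frac{e^{-\epsilon h}-1}{4\sinh^2(h/2)}
=\frac{I_\epsilon}2\,e^{-\epsilon h/2}\frac{h/2}{\sinh(h/2)}.$$
Also $-skY(\n)=is\sum_a(hn_a^2/4+\phi(n_a))$. Therefore
\begin{equation}\label{gsum}
W_k(s,t)=\frac{2^r}{\prod I_{\epsilon_a}}\sum_{0<n_a<k}\Theta(\n)\,\mathcal G(\n),\qquad\mathcal G(\n)=\prod_ae^{hn_a^2/4p_a}.
\end{equation}
For real $\n$ we have $|\mathcal G(\n)|=\exp(-\sigma^2|h||\n|^2/8)$.

Let $\Theta^\delta$ be the part of \eqref{taylor} with $j<\delta k$. Take $\delta_0$ so small that $(C_0\sigma|h|)^jj!\le e^{-2j}$ for these $j$. By Lemma~\ref{size}(2), $\Theta^\delta$ is an entire function of $\n$, with
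\begin{equation}\label{entire}
|\Theta^\delta(\n)|\le C|\n|^{2r}\exp(C_0\sigma|h||\n|^2).
\end{equation}
We claim that replacing the sum in \eqref{gsum} by $\sum_{n_a>0}\Theta^\delta\mathcal G$ makes an exponentially small error. Take $\varepsilon>0$ small in terms of $\delta$ and $\sigma$. There are three things to check.

(a) The terms with some $n_a>\varepsilon k$ are negligible in both sums. For the original sum this follows from Lemma~\ref{heeg}, since $e^{-skY(\n)}$ is exponentially small there. For the new sum it follows from \eqref{entire}, since $\sigma$ is large.

(b) If all $n_a\le\varepsilon k$, Lemma~\ref{size}(1) shows that $\Theta$ differs from its Taylor polynomial in $h$ of degree less than $\delta k$ by at most
$$e^{C_0\varepsilon k}\sum_{d\ge\delta k}(2\pi\sigma\varepsilon)^d.$$
This is exponentially small.

(c) That Taylor polynomial differs from $\Theta^\delta$ by the terms with $j<\delta k\le j+b$. For these terms $1\le e^{j+b-\delta k}$, so they add up to at most
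$$Ce^{-\delta k}|\n|^{2r}\exp(eC_0\sigma|h||\n|^2).$$
The last factor is absorbed by $\mathcal G$. This proves the claim.

The function $\psi=\Theta^\delta\mathcal G$ is even in each $n_a$ and vanishes when $n_a=0$. So $2^r\sum_{n_a>0}\psi=\sum_{\mathbb Z^r}\psi$. By \eqref{entire}, for $\mathbf u,\mathbf v\in\mathbb R^r$,
$$|\psi(\mathbf u+i\mathbf v)|\le Ck^r\exp\bigl((C|\mathbf v|^2-|\mathbf u|^2)/k\bigr).$$
Shifting the contour to $\mathbf v=-\pi k\mathbf g/C$ bounds the Fourier transform of $\psi$ at $\mathbf g\in\mathbb Z^r$ by $k^Ce^{-ck|\mathbf g|^2}$. By Poisson summation, $\sum_{\mathbb Z^r}\psi-\int\psi$ is exponentially small. Integration term by term gives
$$\int_{\mathbb R^r}\psi=\prod_aI_{\epsilon_a}(s)\sum_{j<\delta k}h^jw_j .$$
The series for $w_j$ converge here, since $|p_a|\le2/\sigma^2$. So $W_k-\widehat W_k$ is exponentially small on $\re s=s_1$, uniformly in $t$.

On the part $\re s\ge0$ of the rectangle we have $|W_k-\widehat W_k|\le k^C$, by Lemma~\ref{heeg} and the proof of part 1. Comparing the subharmonic function $\log|W_k-\widehat W_k|$ with a harmonic function, we obtain
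$$\log|W_k-\widehat W_k|\le C\log k-ck\,\cos\frac{\pi\im s}{2\eta}\cdot\frac{\sinh(\pi\re s/2\eta)}{\sinh(\pi s_1/2\eta)}.$$
For $|s|\le\eta/2$ this is the required estimate.
\end{proof}

\subsection{Removal of the damping}

We can now prove the main theorem. The functions $R_j$ are those of \eqref{loop}.

\begin{thm}\label{main}
Let $K$ be any knot, and let $\T\subset S^1$ be a compact set containing no zero of $\Delta$. Then $|R_j|\le C^{j+1}j!$ on $\T$. Fix a sufficiently small $\delta>0$, and put
$$q=e^{2\pi i/k},\qquad S_k(t)=\sum_{j<\delta k}R_j(t)\Bigl(\frac{2\pi i}k\Bigr)^j.$$

1. If $\T\subset\Omega_K$, there are $C,c>0$ such that
$$|J_N(q)-S_k(q^N)|\le Ce^{-ck}$$
for all integers $0<N<k$ with $q^N\in\T$.

2. Put $Z_k^{\rm ab}(N)=\sin(\pi N/k)\,S_k(q^N)$ if $q^N\in\T$, and $Z_k^{\rm ab}(N)=0$ otherwise. Suppose that $m^2$ is interior to $\T$ and that no irreducible representation lies over $(m,l)$. Then $\langle Z_k-Z_k^{\rm ab},\xi_k\rangle$ is exponentially small for every sequence $\xi_k$ concentrated at $(m,l)$.
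\end{thm}

\begin{proof}
We first prove the theorem with $R_j$ replaced by the rational function
$$\tilde R_j(t)=w_j((\epsilon_1,\dots,\epsilon_r),0,t).$$
Then $S_k(t)=\widehat W_k(0,t)$, and the bound on the coefficients is Proposition~\ref{half}(1).

For part 1, let $N_k$ be a color for which the error is largest. Pass to a subsequence of levels realizing the upper limit of $k^{-1}\log|\text{error}|$, and such that $e^{i\pi N_k/k}$ converges to some $m$. The indicator function $\xi_k$ of $N_k$ is concentrated at $m$, and $m^2\in\Omega_K$. Since $\sin(\pi N_k/k)\ge2/k$, it suffices to show that $\langle Z_k-Z_k^{\rm ab},\xi_k\rangle$ is exponentially small.

In both parts, then, $\xi_k$ is concentrated at a point over which all representations are abelian. Moreover its restriction to $\{N:q^N\notin\T\}$ is exponentially small. Define $\widehat Z_k^s$ like $Z_k^{\rm ab}$, with $\widehat W_k(s,\cdot)$ in place of $S_k$, and consider the holomorphic function
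$$g_k(s)=\langle Z_k^s-\widehat Z_k^s,\xi_k\rangle,\qquad|s|<\eta.$$
For $\re s\ge0$ we have $\|Z_k^s\|\le k^C$. Together with Proposition~\ref{half}(2), this gives $c_1>0$ such that
$$|g_k(s)|\le k^Ce^{-c_1k\re s}\qquad(|s|\le\eta/2,\ \re s\ge0).$$
Apply Proposition~\ref{loc}(2) with $\varepsilon=c_1/2$. Since $\|\widehat Z_k^s\|\le k^C$, we obtain $\tau\in(0,\eta/2)$ such that
$$|g_k(s)|\le k^Ce^{c_1\tau k/2}\qquad(|s|=\tau).$$
Use the first estimate on the right half of the circle $|s|=\tau$ and the second on the left half. The mean value inequality for $\log|g_k|$ yields
$$\log|g_k(0)|\le C\log k+c_1\tau k\Bigl(\frac14-\frac1\pi\Bigr).$$
So $g_k(0)$ is exponentially small, as required.

It remains to identify $\tilde R_j$. By Lemma~\ref{open}, $t=e^{2\pi i/d}$ lies in $\Omega_K$ for every large integer $d$. Take $k=dN$. Part 1 and the bound on the $\tilde R_j$ show that $J_N(e^{2\pi i/dN})$ has the asymptotic expansion $\sum\tilde R_j(t)h^j$ as $N\to\infty$. Comparing with \eqref{loop} at $z=2\pi i/d$, we get $\tilde R_j(t)=R_j(t)$ for infinitely many $t$. Both functions are rational, so they are equal.
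\end{proof}

\section{Knot state and the conjectures of Charles and March\'e}

\subsection{The knot state}

In \cite{CM1}, Charles and March\'e identified $\mathcal V_k(\partial E_K)$ with a space of theta functions, and called the image of the vector of $E_K$ the {\it knot state}. In suitable coordinates it is
\begin{equation}\label{state}
\Psi_k(x,y)=\sqrt{\frac\alpha k}\,\sum_{N\in\mathbb Z}e^{-\pi\alpha(N-kx)^2/k}\,e^{-i\pi Ny}\,Z_k(N),\qquad(x,y)\in\mathbb R^2,
\end{equation}
up to a constant multiple of $k^{1/4}$ and an explicit factor of modulus one. The number $\alpha$, with $\re\alpha>0$, records the complex structure on the torus. The point $(x,y)$ corresponds to $(m,l)=(e^{i\pi x},e^{i\pi y})$.

Their first conjecture says that the knot state decays faster than every power of $k$ away from the image of the representations of the knot group. Their second says that at an abelian point, away from the zeros of $\Delta$ and from the image of the irreducible representations, its leading term is $\sin\pi x/\Delta(e^{2\pi ix})$ in our normalization. These are Conjectures 1.1 and 1.2 in the arXiv version of \cite{CM1}. The next theorem proves both, uniformly near the points in question.

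\begin{thm}\label{cm}
Let $K$ be any knot, and let $(m,l)=(e^{i\pi x_0},e^{i\pi y_0})$.

1. If no representation of the knot group lies over $(m,l)$, then $\Psi_k=O(e^{-ck})$ uniformly near $(x_0,y_0)$.

2. Suppose that $y_0=0$, that $\Delta(m^2)\ne0$, and that no irreducible representation lies over $(m,1)$. Let $\T$ be a small closed arc around $m^2$. Then replacing $Z_k$ by $Z_k^{\rm ab}$ changes \eqref{state} by $O(e^{-ck})$, uniformly near $(x_0,0)$. In particular, for $x$ near $x_0$,
$$\Psi_k(x,0)=\frac{\sin\pi x}{\Delta(e^{2\pi ix})}+O(k^{-1}).$$
\end{thm}

\begin{proof}
We have $\Psi_k(x,y)=\langle Z_k,\xi_k^{x,y}\rangle$, where $\xi_k^{x,y}$ is a periodized Gaussian of bounded norm. By Poisson summation, its discrete Fourier transform is also a periodized Gaussian. Hence, if $(x_k,y_k)\to(x,y)$, the sequence $\xi_k^{x_k,y_k}$ is concentrated at $(e^{i\pi x},e^{i\pi y})$.

By compactness and Lemma~\ref{open}, the hypotheses on representations and on $\Delta$ remain true on a compact neighborhood of $(x_0,y_0)$. At each level choose a point of this neighborhood where the error is largest, and pass to a convergent subsequence as in the proof of Theorem~\ref{main}. The two exponential estimates then follow from Proposition~\ref{loc}(1) and Theorem~\ref{main}(2).

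For the last formula, note that $S_k=1/\Delta+O(1/k)$ on $\T$. In the variable $N/k-x$, the Gaussian weights in \eqref{state} have total mass $1+O(e^{-ck})$, first moment $O(e^{-ck})$, and absolute second moment $O(1/k)$. Taylor's formula finishes the proof.
\end{proof}

\subsection{The range of the Melvin-Morton formula}

Keeping only the first term in Theorem~\ref{main}, we obtain the following form of \eqref{mmr}.

\begin{cor}\label{limit}
For every knot $K$,
$$J_N(e^{2\pi i/k})=\frac1{\Delta(e^{2\pi iN/k})}+O(k^{-1}),$$
uniformly for $0<N<k$ with $e^{2\pi iN/k}$ in a compact subset of $\Omega_K$.
\end{cor}

In particular, let $x\in(0,1)$ be rational, with $e^{2\pi ix}\in\Omega_K$. Then \eqref{mmr} holds at $z=2\pi ix$ along the colors $N$ for which $N/x$ is an integer. If $1/x$ is an integer, it holds along all colors.

None of the three conditions in Theorem~\ref{main}(1) can be dropped. The zeros of $\Delta$ must be excluded because they are poles of $R_0$. The other two conditions are already needed for the figure eight knot, for which $\Omega_K=\{|\arg t|<\pi/3\}$ and $\Delta$ has no zero on $S^1$.

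For this knot, the microsupport of the knot state is the whole image of the representation space \cite{CM1,CM2}. If the conclusion of Theorem~\ref{main}(1) held on an open arc, the microsupport over that arc would be contained in $\{l=1\}$. So the conclusion fails on every open arc that is not contained in $\Omega_K$.

The level must also be an integer. For the same knot and irrational $x\in(5/6,1)$, Murakami \cite{Mu} showed that $J_N(e^{2\pi ix/N})$ grows exponentially, although $e^{2\pi ix}\in\Omega_K$.

We have not proved that $\Omega_K$ is the exact range for each individual knot. That would require excluding cancellation among the contributions of irreducible representations.

\medskip
\noindent{\bf Remark:} At the end of \cite{LW}, Lin and Wang ask whether the zeros of the Alexander polynomial can be observed in the limit, as phase transitions are in statistical mechanics. Theorem~\ref{cm} gives an answer for zeros on the unit circle. Suppose that irreducible representations lie over $(m,1)$ for only finitely many $m$. Then the local averages $\Psi_k(x,0)$ of the colored Jones polynomials converge to $\sin\pi x/\Delta(e^{2\pi ix})$ for all but finitely many $x\in(0,1)$, whether or not $e^{2\pi ix}$ lies in $\Omega_K$. Every zero of $\Delta$ on the unit circle is then a pole of this limit.

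\end{document}
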